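# Model categories are equivalent to bicomplete ∞-categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the localization of model categories and left Quillen functors at the Quillen equivalences is the ∞-category of complete, cocomplete, locally small ∞-categories and left adjoints. No presentability or generation hypothesis is made. In particular, every such ∞-category has a model, the model is unique up to Quillen equivalence, and every adjunction comes from a Quillen adjunction. The model can always be chosen proper, which answers a question of Rezk.

## 1. Introduction

Mazel-Gee [MG1] asked precisely which ∞-categorical phenomena Quillen adjunctions and Quillen equivalences encode. He proved that every Quillen adjunction induces an adjunction of ∞-categories. We prove the converse, including uniqueness and all higher coherences.

Fix an inaccessible cardinal κ; *small* means of size less than κ. We call a category or ∞-category **bicomplete** if it has small limits and colimits, is locally small, and has at most κ equivalence classes of objects. The last condition says only that the objects form a class. A **model category** is a bicomplete ordinary category with a model structure. As in [Lu, A.2.1.1], factorizations need not be functorial.

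Let **Mod** be the (2,1)-category of model categories, left Quillen functors and natural isomorphisms. Let **Bic** be the ∞-category of bicomplete ∞-categories and left adjoints. Inverting the weak equivalences between cofibrant objects defines a functor

$$\Gamma:\mathbf{Mod}\to\mathbf{Bic},\qquad \Gamma M=M^c[W^{-1}]\simeq M[W^{-1}].$$

**Theorem A.** *The functor Γ induces an equivalence of ∞-categories*

$$\mathbf{Mod}[\text{Quillen equivalences}^{-1}]\simeq\mathbf{Bic}.$$

**Theorem B.**

1. *Every bicomplete ∞-category is equivalent to ΓK for a left and right proper model category K.*
2. *Every adjunction between bicomplete ∞-categories is induced by a Quillen adjunction. One can take this to be the identity adjunction between two proper model structures on one category.*
3. *For model categories M and N, every equivalence ΓM ≃ ΓN is induced by a zigzag of six Quillen equivalences.*
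4. *Every model category is connected to a proper one by a zigzag of three Quillen equivalences.*

**Previous results.** The construction of Γ and its basic properties are due to Dwyer–Kan [DK], Mazel-Gee [MG1], Hinich [Hi], Barnea–Harpaz–Horel [BHH] and Cisinski [Ci]. The best converses I know either assume presentability or treat only half of a model structure.

- Dugger [Du] and Lurie [Lu, A.3.7.6] showed that combinatorial model categories present exactly the presentable ∞-categories. Pavlov [Pa] proved the analogue of Theorem A for these two classes.
- Szumiło [Sz] proved that cofibration categories and finitely cocomplete ∞-categories have equivalent homotopy theories, with variants for infinite colimits.
- Rezk [Re] constructed proper models for simplicial algebras. He posed as open the question whether the homotopy theory of every model category has a proper model. In the combinatorial case one can arrange left properness [Du] or right properness [BH].

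Theorems A and B cover all bicomplete ∞-categories, and B(4) answers Rezk's question. The conventions above matter: we do not claim that our models have functorial factorizations, and we do not treat model categories having only finite limits and colimits.

**Method.** The main step is Theorem 4.1. Starting from two objects, we adjoin colimits, limits and factorizations in turn, κ times, while maintaining a functor to the given ∞-category. The difficulty is to keep cell attachments homotopically correct after new limits have been adjoined. We do this by forcing cofibrations to be monomorphisms and fibrations to be epimorphisms orthogonal to them.

The alternation is inspired by Joyal's free bicompletion [Jo]. Specifying a new object by its incoming and outgoing maps is the idea of the Isbell envelope. Section 6 uses a simple instance of the Grothendieck construction for model categories [HP].

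## 2. Results used

We use standard ∞-category theory from [Lu] and the following facts. Write γ: M → ΓM for the localization functor.

**(F1)** The functor $M^c[W^{-1}]\to M[W^{-1}]$ is an equivalence, and Quillen adjunctions induce adjunctions [MG1]. Consequently a left Quillen functor F is a Quillen equivalence exactly when ΓF is an equivalence.

**(F2)** The ∞-category ΓM is bicomplete. The functor γ preserves the initial object and pushouts of spans of cofibrations between cofibrant objects ([BHH], [Ci, Chapter 7]).

**(F3)** For a finite poset J, the functor $\Gamma(M^J)\to\mathrm{Fun}(J,\Gamma M)$ is an equivalence [Ci, §7.9]. In particular, a map in Fun(J, ΓM) from a projectively cofibrant diagram to an objectwise fibrant diagram is represented by a strict map.

**(F4)** For an ∞-category X with weak equivalences W, let $W_n\subset\mathrm{Fun}([n],X)$ be the wide subcategory of objectwise weak equivalences. The complete Segal space generated by $[n]\mapsto|W_n|$ is naturally that of $X[W^{-1}]$ [MG2].

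A *model structure on an ∞-category* is defined by the usual axioms, where lifting means that the space of diagonal fillers is nonempty [MG3]. The retract argument applies as usual, so cofibrations and trivial cofibrations are stable under pushout. In the *trivial* model structure, the weak equivalences are the equivalences and every map is both a cofibration and a fibration.

## 3. Resolutions

Let ρ: Y → X be a functor of ∞-categories, and let i: a → b and p: u → v be maps in Y. Write **i ⋔ p** (relative to ρ) if, for every square σ from i to p, the map

$$\{\text{fillers of }\sigma\}\to\{\text{fillers of }\rho\sigma\}$$

is surjective on π₀. Equivalently, put $H=Y(-,v)\times_{X(\rho-,\rho v)}X(\rho-,\rho u)$. Then i ⋔ p says that

$$Y(b,u)\to Y(a,u)\times_{H(a)}H(b)\tag{1}$$

is surjective on π₀.

Maps of spaces that are surjective on π₀ are stable under composition, retracts, pullback and limits of continuous well-ordered towers. This gives the following closure property.

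**(Cl)** *For fixed p, the class of i with i ⋔ p is closed under composition, retracts, and those pushouts and transfinite composites that ρ preserves. The dual holds for fixed i.*

**Definition 3.1.** A **resolution** is a functor ρ: Y → X between bicomplete ∞-categories that preserves initial and terminal objects, together with retract-closed classes 𝓛 and 𝓡 of maps in Y, such that:

- **(R1)** for every map f in Y, every factorization of ρf in X is equivalent, as a factorization of ρf, to the image of a factorization f = pi with i ∈ 𝓛 and p ∈ 𝓡;
- **(R2)** i ⋔ p for all i ∈ 𝓛 and p ∈ 𝓡.

Two consequences follow directly. First, resolutions τ: Z → Y and ρ: Y → X compose, with classes $\mathcal L_\tau\cap\tau^{-1}\mathcal L_\rho$ and $\mathcal R_\tau\cap\tau^{-1}\mathcal R_\rho$. Second, a model structure (W, Cof, Fib) on X gives a **lifted model structure** on Y:

$$(\rho^{-1}W,\quad \mathcal L\cap\rho^{-1}\mathrm{Cof},\quad \mathcal R\cap\rho^{-1}\mathrm{Fib}).$$

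Its factorizations come from (R1) and its lifts from (R2).

**Lemma 3.2.** *Let ρ: Y → X be a functor between bicomplete ∞-categories that preserves finite limits and colimits. If ρ has a fully faithful left adjoint l, then it is a resolution, where 𝓡 consists of all maps and 𝓛 consists of the maps a → b for which $a\sqcup_{l\rho a}l\rho b\to b$ is an equivalence. Dually, if ρ has a fully faithful right adjoint, then it is a resolution in which 𝓛 consists of all maps.*

*Proof.* A factorization ρa → c → ρb lifts to $a\to a\sqcup_{l\rho a}lc\to b$. For a → b in 𝓛 we have

$$Y(b,-)\simeq Y(a,-)\times_{X(\rho a,\rho-)}X(\rho b,\rho-),$$

so ρ induces equivalences on the relevant spaces of fillers. ∎

**Lemma 3.3.** *Let ρ: K → X be a resolution with K an ordinary category.*

1. *The lift of the trivial model structure is proper, and ρ induces an equivalence ΓK ≃ X.*
2. *For the lift of any model structure (W, Cof, Fib), ρ induces an equivalence $\Gamma K\simeq X[W^{-1}]$.*

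*Proof.* (1) The cofibrations are 𝓛 and the fibrations are 𝓡. We first show that ρ preserves every pushout $b'=a'\sqcup_ab$ with a → b in 𝓛.

Put $c=\rho a'\sqcup_{\rho a}\rho b$, with comparison map v: c → ρb′. By (R1), lift ρa′ → c → ρb′ to a′ → z → b′, with p: z → b′ in 𝓡. By (R2), the filler ρb → c lifts to a filler b → z of the square from a → b to p. This gives a section s: b′ → z of p under a′. Then v∘ρs ≃ id. The universal property of c gives ρs∘v ≃ id. So v is an equivalence.

Left properness follows, and right properness is dual.

By (F2) and (F3), the induced functor T: ΓK → X now preserves finite colimits. It is essentially surjective by (R1) applied to ∅ → ∗. For every map a′ → a and object z of ΓK, the map

$$\mathrm{Map}(a,z)\to\mathrm{Map}(a',z)\times_{\mathrm{Map}(Ta',Tz)}\mathrm{Map}(Ta,Tz)$$

is surjective on π₀. To see this, represent a′ → a by a cofibration between cofibrant objects and z by a fibrant object. Every map a′ → z is then represented strictly, and (R2) applies to z → ∗.

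Take $a'=S^{n-1}\otimes a$ for n ≥ 0, with $S^{-1}=\varnothing$. Since T preserves this colimit, each homotopy fiber of Map(a,z) → Map(Ta,Tz) is nonempty, and every map from a sphere to it is nullhomotopic. Thus T is fully faithful.

(2) Applying (R1) twice shows that every arrow of X is equivalent to the image of an arrow of K. So by (1), inverting $\rho^{-1}W$ in K has the same universal property as inverting W in X. ∎

## 4. Existence of ordinary resolutions

**Theorem 4.1.** *Every bicomplete ∞-category C has a resolution π: K → C with K an ordinary category.*

We fix C throughout this section.

### 4.1. Stages

A **stage** is a small ordinary category B with a functor π: B → C and small sets of the following marked data:

- colimit cocones and limit cones of small shape;
- monomorphisms and epimorphisms, such that every commutative square from a marked epimorphism to a marked monomorphism has a diagonal filler;
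- a subset of the marked monomorphisms, called **cells**, and a subset of the marked epimorphisms, called **cocells**.

An **extension** of stages is a full inclusion B ⊂ B′ that commutes with π and preserves all markings. We also require that, for all b ∈ B, the map B′(b,u) is bijective for each new cell u, and the map B′(v,b) is bijective for each new cocell v. Extensions compose, and the union of a small chain of extensions is a stage extending each member.

These definitions are self-dual. Each "left" notion below has a "right" version, obtained by passing to $B^{op}\to C^{op}$.

Presheaves are set-valued unless stated otherwise, and h denotes the Yoneda embedding.

- A presheaf is **separated** if it takes marked epimorphisms to injections.
- A **sheaf** is a separated presheaf that takes marked cocones to limit cones.
- A map F → G of presheaves is **closed** if it is injective and, for every marked epimorphism e: a → b and every g ∈ G(b), the condition $e^*g\in F(a)$ implies g ∈ F(b).

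Representables are sheaves, and h takes marked monomorphisms to closed maps. The sheaves form a small-orthogonality class Sh(B). So Sh(B) is locally presentable, reflective in presheaves, and closed under θ-filtered colimits for some small regular θ [AR, §1.C].

Separated presheaves and closed maps are stable under filtered colimits of presheaves, and closed maps compose. We also have:

**(P)** *If F → G is closed and F → F′ is any map, then the presheaf pushout $F'\to F'\sqcup_FG$ is closed. Its target is separated if F′ and G are.*

Indeed, the value of the pushout at b is F′(b) ⊔ (G(b)∖F(b)), and restriction along a marked epimorphism respects this decomposition.

For a presheaf F, put

$$\pi_!F=\operatorname*{colim}_{hb\to F}\pi b\in C.$$

This is the restriction of a colimit-preserving functor on presheaves of spaces. Hence **$\pi_!$ preserves filtered colimits of presheaves and presheaf pushouts along injections**.

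A **cell sequence** is a small continuous chain $(F_\xi)_{\xi\le\delta}$ in Sh(B) in which each successor map is an isomorphism or a pushout in Sh(B) of hu for a cell u. Its composite is a **cellular map**. The **cellular colimits** are the pushouts in Sh(B) along cellular maps and the colimits in Sh(B) of nonempty continuous well-ordered chains of cellular maps. By pasting and transfinite induction, a functor preserves all cellular colimits once it preserves pushouts of cells and takes cell sequences to continuous chains.

**Definition 4.2.** A stage is **left tame** if cellular maps are closed and $\pi_!$ preserves cellular colimits. It is **left flat** if every closed map between sheaves lies in the closure of

$$\{hm: m\text{ a marked monomorphism}\}$$

under filtered colimits in the arrow category of presheaves.

Identity maps are closed, so on a left flat stage every sheaf is an iterated filtered colimit of representables.

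### 4.2. Preserving tameness

**Lemma 4.3.** *Let j: B ⊂ B′ be an extension with no new marked cocones. If B is left tame and left flat, then B′ is left tame, and $j^*:\mathrm{Sh}(B')\to\mathrm{Sh}(B)$ preserves cellular colimits.*

*Proof.* Let $j_!$ be left Kan extension of presheaves, so that $j^*j_!\cong\mathrm{id}$. It preserves representables and filtered colimits. Flatness therefore gives two facts.

- (a) For G ∈ Sh(B), the presheaf $j_!G$ is separated on B′, and $\pi_!G\to\pi_!j_!G$ is an equivalence.
- (b) The functor $j_!$ takes closed maps between sheaves to closed maps on B′.

A presheaf on B′ is a sheaf exactly when it is separated and its restriction to B is a sheaf.

Let $(F_d)$ be a diagram in Sh(B′). Put $G_d=j^*F_d$, and let G be the colimit of the $G_d$ in Sh(B). Using presheaf colimits, form

$$F=(\operatorname{colim}F_d)\sqcup_{\operatorname{colim}j_!G_d}j_!G.\tag{2}$$

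Then $j^*F=G$. By adjunction, $\mathrm{Hom}(F,Z)=\lim\mathrm{Hom}(F_d,Z)$ for every sheaf Z on B′. Thus F is the colimit in Sh(B′) whenever it is separated.

*Attaching a new cell.* Let u: a → b be a new cell, attached along $ha\to F_0$. The presheaf pushout $F_1$ is separated and $F_0\to F_1$ is closed, by (P). Since $j^*hu$ is invertible, $j^*F_1=j^*F_0$. So $F_1$ is the pushout in sheaves, and both $j^*$ and $\pi_!$ preserve it.

*Attaching an old cell.* Now let u be a cell of B. Let $G_1$ be the pushout of $G_0=j^*F_0$ along hu in Sh(B). Formula (2) simplifies to

$$F_1=F_0\sqcup_{j_!G_0}j_!G_1.$$

The map $j_!G_0\to j_!G_1$ is closed, by tameness and (b). By (a) and (P), $F_1$ is separated and $F_0\to F_1$ is closed. So $F_1$ is the pushout in sheaves and $j^*$ preserves it. Moreover,

$$\pi_!F_1\simeq\pi_!F_0\sqcup_{\pi_!G_0}\pi_!G_1\simeq\pi_!F_0\sqcup_{\pi a}\pi b.$$

*Cell sequences.* We show by induction on δ that a cell sequence $(F_\xi)_{\xi\le\delta}$ has closed transition maps, restricts to a cell sequence, and is taken by $\pi_!$ to a continuous chain. The successor step was just proved.

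Let δ be a limit ordinal, and let G be the colimit in Sh(B) of $G_\xi=j^*F_\xi$ for ξ < δ. Each $G_\xi\to G$ is cellular, hence closed. By (b), the map

$$U=\operatorname{colim}_{\xi<\delta}j_!G_\xi\longrightarrow j_!G$$

is closed. By (P), the presheaf F of (2) is separated, so $F=F_\delta$, and each $F_\xi\to F_\delta$ is closed. By (a) and tameness of B, the functor $\pi_!$ inverts $U\to j_!G$. Applying $\pi_!$ to (2) gives $\pi_!F_\delta\simeq\operatorname{colim}_{\xi<\delta}\pi_!F_\xi$. ∎

**Lemma 4.4.** *Let B be the union of a nonempty small chain of extensions of left tame, left flat stages $B_\alpha$. Suppose the restriction functors between the categories $\mathrm{Sh}(B_\alpha)$ preserve cellular colimits. Then B is left tame and left flat, and each restriction $\mathrm{Sh}(B)\to\mathrm{Sh}(B_\alpha)$ preserves cellular colimits.*

*Proof.* We have $\mathrm{Sh}(B)=\lim\mathrm{Sh}(B_\alpha)$, and a map is closed exactly when all its restrictions are closed. For a cell u of B, the restriction of hu to $B_\alpha$ is either represented by a cell or invertible. So pushouts of cells, and inductively cell sequences, are computed componentwise in this limit.

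It follows that the restrictions preserve cellular colimits and that cellular maps are closed. The category of elements of F is the filtered union of those of its restrictions, so $\pi_!F\simeq\operatorname{colim}_\alpha\pi_!(F|B_\alpha)$. This proves tameness.

With $j_\alpha:B_\alpha\subset B$, we have naturally $F=\operatorname{colim}_\alpha j_{\alpha!}j_\alpha^*F$. Each $j_{\alpha!}$ preserves representables and filtered colimits. This proves flatness. ∎

**Lemma 4.5 (adjoining colimits).** *Let B be left tame. For arbitrarily large small regular λ, the category B⁺ of sheaves of total cardinality less than λ is, up to equivalence, an extension of B with these properties:*

1. *its functor to C is $\pi_!$, and it has no new marked cones, cells or cocells;*
2. *every λ-small diagram in B⁺ has a marked colimit, computed as in Sh(B);*
3. *restriction Sh(B⁺) → Sh(B) is an equivalence, and B⁺ is left tame and left flat.*

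*Proof.* By the uniformization theorem [AR, 2.19], there are arbitrarily large λ such that Sh(B) is locally λ-presentable and its inclusion into presheaves preserves λ-filtered colimits and λ-presentable objects. Take λ larger than the size of B and of all marked diagrams. Then B⁺ consists exactly of the λ-presentable sheaves, and it is closed under λ-small colimits.

Keep the old markings. In addition, mark a colimit of each λ-small diagram, taking shapes up to isomorphism, and mark all closed maps in B⁺ as monomorphisms.

Old marked cones remain limits because h preserves limits. Old marked cocones remain colimits by the sheaf condition. Marked epimorphisms remain epimorphisms by separatedness. The required diagonal fillers exist by the definition of a closed map. So B⁺ is an extension of B.

The presheaves on B⁺ that take λ-small colimits to limits are exactly the functors Hom(−,F) for F ∈ Sh(B) [AR, 1.46]. They are automatically separated. This gives the equivalence in (3). The equivalence respects cells and closed maps. It also respects $\pi_!$, since the two versions agree on B⁺ and preserve λ-filtered colimits. Hence B⁺ is left tame.

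Finally, let F → G be a closed map of sheaves. Write G as a λ-filtered colimit of objects $G_d\in B^+$. The maps $F\times_GG_d\to G_d$ are closed maps in B⁺, and their colimit is F → G. This colimit is pointwise on B⁺, so B⁺ is left flat. ∎

### 4.3. Adjoining factorizations

For an ordinary category B with a functor π: B → C, define the ∞-category of **decorated arrows**

$$\mathcal D(B)=\mathrm{Fun}([1],B)\times_{\mathrm{Fun}([1],C)}\mathrm{Fun}([2],C),$$

where [1] is the edge {0<2} of [2]. An object d is an arrow sd → td in B together with a factorization πsd → c(d) → πtd in C.

Identity arrows with their trivial factorizations embed B fully faithfully in 𝒟(B), and

$$\mathcal D(b,d)\simeq B(b,sd),\qquad \mathcal D(d,b)\simeq B(td,b).\tag{3}$$

So the embedding has both adjoints and preserves limits and colimits. There are natural maps sd → d → td, and the functor c: 𝒟(B) → C extends π. In 𝒟(B), the relation ⋔ is taken relative to c.

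A map d → d′ consists of a commutative square from sd → td to sd′ → td′, together with a filler of the induced square from πsd → c(d) to c(d′) → πtd′. By (3), this gives

$$(sd\to d)\ \pitchfork\ (d'\to td').\tag{4}$$

In the next lemma we identify B with its image in Sh(B), which maps to C by $\pi_!$.

**Lemma 4.6.** *Let B be left tame, and let Λ be a set of maps of B that are cellular in Sh(B). Let $d_0\in\mathcal D(B)$ have underlying arrow x → y. There is a map $d_0\to d_1$ in 𝒟(Sh(B)), inducing identities under t and c, such that:*

1. *$x\to P=sd_1$ is a small transfinite composite of pushouts of maps in Λ;*
2. *$i\pitchfork(d_1\to y)$ for all i ∈ Λ.*

*Proof.* This is a version of Quillen's small object argument. For a sheaf F, put

$$H(F)=\mathrm{Hom}(F,y)\times_{C(\pi_!F,\pi y)}C(\pi_!F,c(d_0)).$$

By tameness, H takes cellular colimits to limits. Hence these colimits lift to the ∞-category of pairs (F,r) with r ∈ H(F). Such a pair determines a decorated arrow F → y, and $d_0$ is a pair with F = x.

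A *problem* for (F,r) is a map a → b in Λ together with a component of $F(a)\times_{H(a)}H(b)$. It is *solved* if that component is hit by F(b). The problems form a small set. Each problem gives an extension of r to $F\sqcup_ab$ in which it is solved.

Choose a small regular θ such that θ-filtered colimits of sheaves are pointwise. Build a continuous chain of pairs $(P_\xi,r_\xi)_{\xi\le\theta}$ starting at $d_0$. Obtain $P_{\xi+1}$ by solving all problems for $P_\xi$, one after another.

Filtered colimits of spaces commute with pullbacks. So every problem for $P=P_\theta$ comes from an earlier term, and is therefore solved. By (1) and (3), this is assertion 2. ∎

**Lemma 4.7.** *Let B be a stage and Σ a small set of objects of 𝒟(B). There is an extension B ⊂ B′, with new objects $z_d$ for d ∈ Σ and no new marked cones or cocones, and a functor ψ: B′ → 𝒟(B) under B, such that:*

1. *$\psi z_d=d$, and the functor B′ → C is cψ;*
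2. *ψ is surjective on π₀ of all mapping spaces, and is an equivalence on those whose source or target lies in B.*

*Proof.* Form a graph with vertex set Σ and one edge for each component of each mapping space. Let D be its free category. This is also the free ∞-category on the graph, so choosing representatives gives a functor D → 𝒟(B). In particular we have functors s,t: D → B.

Define B′ by adding objects $z_d$ to B, with

$$B'(b,z_d)=B(b,sd),\qquad B'(z_d,b)=B(td,b),$$

$$B'(z_d,z_{d'})=B(td,sd')\sqcup D(d,d').$$

Write $l_d:sd\to z_d$ and $r_d:z_d\to td$ for the maps corresponding to identities. An element g of the first summand stands for $l_{d'}gr_d$. Composition is determined by that of B and D and by the rules

$$r_dl_d=(sd\to td),\qquad \phi\, l_d=l_{d'}\,s(\phi),\qquad r_{d'}\,\phi=t(\phi)\,r_d$$

for φ ∈ D(d,d′).

We claim that B′ is the pushout $B^\sharp=B\sqcup_{D\times[1]}(D\times[2])$ *in ∞-categories*. A presheaf of spaces on $B^\sharp$ consists of a presheaf F on B and a factorization $t^*F\to Z\to s^*F$ of the canonical map of presheaves on D. Along $B^\sharp\to B'$, the presheaves represented by b and $z_d$ restrict to

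$$(hb,\ Z=t^*hb)\qquad\text{and}\qquad(h(sd),\ Z=t^*h(sd)\sqcup D(-,d)).$$

The spaces of maps from these to an arbitrary (F,Z) are F(b) and $F(sd)\times_{F(sd)}Z(d)=Z(d)$, respectively. So they are the representable presheaves of $B^\sharp$. Thus $B^\sharp\to B'$ is fully faithful. It is also essentially surjective, which proves the claim.

The natural factorization sd → d → td now defines ψ. Assertion 2 follows from (3) and the choice of D.

Keep the old markings, mark each $l_d$ as a monomorphism and a cell, and mark each $r_d$ as an epimorphism and a cocell. The functors $B'(-,z_d)$ and $B'(z_d,-)$ restrict to representable functors on B. Hence old limits, colimits, monomorphisms and epimorphisms remain such. The displayed hom-sets show that $l_d$ is monic and $r_d$ is epic. They also show that $B'(b,l_d)$ and $B'(r_d,b)$ are bijective for b ∈ B.

These bijections give the required fillers when exactly one of the two marked maps is new. A square from $r_d$ to $l_{d'}$ is given by two maps td → sd′, and it commutes exactly when they are equal. Their common value is a filler. So B′ is a stage extending B. ∎

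### 4.4. Proof of Theorem 4.1

Write a set of representatives for the objects of C as an increasing union of small sets $C_\alpha$, for α < κ. We construct extensions

$$B_\alpha\subset B_\alpha^+\subset B_\alpha^{++}\subset B_{\alpha+1}\qquad(\alpha<\kappa)$$

and increasing sets $\mathcal L_\alpha,\mathcal R_\alpha$ of maps of $B_\alpha$, taking unions at limit ordinals. They will satisfy:

- (i) maps in $\mathcal L_\alpha$ are cellular in $\mathrm{Sh}(B_\alpha)$, and dually for $\mathcal R_\alpha$;
- (ii) $\mathcal L_\alpha\pitchfork\mathcal R_\alpha$;
- (iii) $B_\alpha$ is left tame and $B_\alpha^+$ is right tame.

Condition (ii) persists under extensions because they are full. Condition (i) persists because the left adjoint of restriction of sheaves preserves colimits and representables. We can always make the functors to C agree strictly, since restriction along an inclusion of simplicial sets is an isofibration of functor ∞-categories.

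Start with $B_0=\{0\to1\}$, mapping to ∅ → ∗. Mark 0 as initial and 1 as terminal, mark nothing else, and let $\mathcal L_0=\mathcal R_0=\varnothing$.

**One round.** Choose representatives of all $d_0\in\mathcal D(B_\alpha)$ with $c(d_0)\in C_\alpha$. They form a small set.

*Step 1.* For each $d_0$, with underlying arrow x → y, apply Lemma 4.6 with $\Lambda=\mathcal L_\alpha$. This gives $d_0\to d_1$, where $d_1$ has underlying arrow P → y. Form $B_\alpha^+$ by Lemma 4.5. Choose λ > |α| so large that all the chains constructing the maps x → P lie in $B_\alpha^+$ and have length less than λ.

*Step 2.* Apply the dual of Lemma 4.6 to $B_\alpha^+$, $\mathcal R_\alpha$ and each $d_1$. This gives $d\to d_1$, inducing identities under s and c, where d has underlying arrow P → Q. The map Q → y is an inverse transfinite composite of pullbacks of maps in $\mathcal R_\alpha$. Form $B_\alpha^{++}$ by the dual of Lemma 4.5, again with a cardinal exceeding |α| and large enough for all these constructions.

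*Step 3.* Form $B_{\alpha+1}$ by applying Lemma 4.7 to the objects $d\in\mathcal D(B_\alpha^{++})$. Add the composites $x\to P\to z_d$ to $\mathcal L_\alpha$, and add the composites $z_d\to Q\to y$ to $\mathcal R_\alpha$.

The maps $d_0\to d_1\leftarrow d$ show that π takes $x\to z_d\to y$ to the factorization prescribed by $d_0$.

**Verification of (i).** The map x → P is cellular and $P\to z_d$ is a cell. The other half is dual.

**Verification of (ii).** Work in $\mathcal D(B_\alpha^{++})$, and let d and d′ be two of the chosen objects, possibly equal. Steps 1 and 2 give

$$\mathcal L_\alpha\pitchfork(d'\to y'),\qquad(P\to d)\pitchfork\mathcal R_\alpha.$$

For the first relation we use that $d'\to d_1'$ is the identity under s and c, so that by (3) it does not change the map (1).

The colimits constructing x → P were marked in $B_\alpha^+$. They therefore remain colimits in $B_\alpha^{++}$ and in $\mathcal D(B_\alpha^{++})$. By tameness, c preserves them. The dual holds for the limits constructing Q′ → y′. So (Cl) gives

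$$(x\to P)\pitchfork\mathcal R_\alpha,\qquad(x\to P)\pitchfork(d'\to y'),\qquad(P\to d)\pitchfork(Q'\to y').$$

By (4) we also have (P → d) ⋔ (d′ → Q′). Closure under composition now gives

$$(x\to d)\pitchfork\mathcal R_\alpha,\qquad(x\to d)\pitchfork(d'\to y').$$

Thus $\psi\mathcal L_{\alpha+1}\pitchfork\psi\mathcal R_{\alpha+1}$. All sources of maps in $\mathcal L_{\alpha+1}$ and all targets of maps in $\mathcal R_{\alpha+1}$ lie in $B_\alpha^{++}$. By Lemma 4.7(2), ψ is therefore an equivalence on the spaces of squares in question, and is surjective on components of the spaces of diagonal maps. Hence $\mathcal L_{\alpha+1}\pitchfork\mathcal R_{\alpha+1}$.

**Verification of (iii).** We carry two further statements through the induction: the stages $B_\alpha^+$ satisfy the hypotheses of Lemma 4.4, and the stages $B_\alpha^{++}$ satisfy the dual hypotheses.

- For α = 0, condition (iii) is automatic, since there are no cells or cocells.
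- For α + 1, apply Lemma 4.3 to $B_\alpha^+\subset B_{\alpha+1}$, which has no new marked cocones. Apply its dual to $B_\alpha^{++}\subset B_{\alpha+1}^+$, which has no new marked cones.
- For a limit ordinal δ, the stage $B_\delta$ is the union of the earlier $B_\alpha^+$ and also of the earlier $B_\alpha^{++}$. By Lemma 4.4 and its dual, it is tame and flat on both sides. Apply the dual of Lemma 4.3 to $B_\delta\subset B_\delta^+$.

In each case, Lemma 4.5 and its dual give the required tameness and flatness of the next stages B⁺ and B⁺⁺. The restriction functors to earlier stages are composites of those covered by these lemmas and the induction hypothesis. So the two further statements persist.

**Conclusion.** Let $K=\bigcup_{\alpha<\kappa}B_\alpha$. It is locally small because all inclusions are full, and it has at most κ objects. Every small diagram lies in some stage and acquires a marked colimit and a marked limit at later stages. These remain a colimit and a limit in K. So K is bicomplete, and π preserves its initial object 0 and terminal object 1.

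Let 𝓛 and 𝓡 be the retract closures of $\bigcup\mathcal L_\alpha$ and $\bigcup\mathcal R_\alpha$. Every decorated arrow of K is treated in some round, which gives (R1). Condition (ii) and (Cl) give (R2). ∎

Together with Lemma 3.3, this proves Theorem B(1).

## 5. Diagrams of adjunctions

**Proposition 5.1.** *Let J be a finite poset and $E_\bullet:J\to\mathbf{Bic}$ a diagram. Suppose each $E_j$ has a model structure, and the transition functors $F_{jj'}$ preserve cofibrations and trivial cofibrations.*

*Then there are an ordinary category K, resolutions $\pi_j:K\to E_j$ with classes $\mathcal L_j,\mathcal R_j$, and coherent transformations $F_{jj'}\pi_j\to\pi_{j'}$, with the following properties. Write $K_j$ for K with the model structure lifted along $\pi_j$.*

1. *For k → k′ in $\mathcal L_j$ and j ≤ j′, the map*
$$\pi_{j'}k\sqcup_{F_{jj'}\pi_jk}F_{jj'}\pi_jk'\to\pi_{j'}k'$$
*is an equivalence.*
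2. *The identity $K_j\to K_{j'}$ is left Quillen for j ≤ j′.*
3. *The $\pi_j$ form a natural transformation $K_\bullet^c\to E_\bullet$.*

*Proof.* The cocartesian fibration over J classified by $E_\bullet$ is also cartesian. Let X be its ∞-category of all sections, and let $X_{\ge j}$ be that of sections over $J_{\ge j}$. These are bicomplete, with limits and colimits computed fiberwise [Lu, 5.1.2.2].

We use relative Kan extensions [Lu, §4.3.2]. The restriction $X\to X_{\ge j}$ has a fully faithful right adjoint, since the fibers are complete and the right adjoint transition functors preserve limits. The evaluation $X_{\ge j}\to E_j$ has the fully faithful left adjoint $e\mapsto(F_{jj'}e)_{j'\ge j}$. Both are resolutions by Lemma 3.2.

By Theorem 4.1, choose a resolution K → X with K ordinary and with left class 𝓛. Let $\pi_j$ be the composite resolution

$$K\to X\to X_{\ge j}\to E_j.$$

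The transformations $F_{jj'}\pi_j\to\pi_{j'}$ are the structure maps of sections. By Lemma 3.2, $\mathcal L_j$ consists exactly of the maps in 𝓛 that satisfy assertion 1 for all j′ ≥ j.

Pasting of pushouts gives $\mathcal L_j\subset\mathcal L_{j'}$. If i is a cofibration or trivial cofibration of $K_j$, then $\pi_{j'}i$ is a pushout of $F_{jj'}\pi_ji$, and so is a map of the same kind. This proves assertion 2.

If k is cofibrant in $K_j$, assertion 1 for ∅ → k says that $F_{jj'}\pi_jk\to\pi_{j'}k$ is an equivalence. So evaluation of sections, restricted to the Grothendieck construction of $K_\bullet^c$, preserves cocartesian edges. This is assertion 3. ∎

Taking J = [1] with trivial model structures, and applying Lemma 3.3, proves Theorem B(2).

## 6. Comparison with a given model category

For uniqueness we must compare a given model category M with ΓM. The functor γ is not in general an adjoint. We replace it by a span of left adjoints M ← E(M) → ΓM.

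Give the arrow category A(M) of M the following model structure. A map (x → m) → (x′ → m′) is:

- a weak equivalence if x → x′ is a weak equivalence and m → m′ is an isomorphism;
- a cofibration if x → x′ is a cofibration;
- a fibration if $x\to x'\times_{m'}m$ is a fibration.

The two factorizations are obtained by factoring x → x′ over m′ and $x\to x'\times_{m'}m$ over m. In each lifting problem the codomain component is forced, and what remains is a lifting problem in M.

Put **E(M) = ΓA(M)**. This defines a functor **Mod** → **Bic**. Taking domains and codomains gives functors, natural in M,

$$\mathrm{dom}:E(M)\to\Gamma M,\qquad\mathrm{cod}:E(M)\to M.$$

They have fully faithful right adjoints, given by x ↦ (x → ∗) and by $\delta(m)=\mathrm{id}_m$. Indeed, these adjunctions exist before localization, have invertible counits, and consist of functors preserving the maps being inverted. The restriction $\delta:M^c\to E(M)$ is natural in M, and naturally

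$$\mathrm{cod}\circ\delta=\text{inclusion},\qquad\mathrm{dom}\circ\delta=\gamma.\tag{5}$$

**Lemma 6.1.** *The ∞-category E(M) has a model structure whose weak equivalences are the maps inverted by dom and whose fibrations are the maps taken by cod to fibrations. Moreover:*

1. *dom is the localization at the weak equivalences;*
2. *cod, and E(F) for every left Quillen functor F, preserve cofibrations and trivial cofibrations;*
3. *every cofibrant object lies in the essential image of $\delta:M^c\to E(M)$.*

*Proof.* Define the cofibrations by left lifting against trivial fibrations. The retract and two-out-of-three axioms are clear.

Call a map (a → m) → (b → n) of A(M) *special* if a → b is a cofibration between cofibrant objects and $m\sqcup_ab\to n$ is a trivial cofibration. Call it *trivial special* if in addition a → b is a weak equivalence.

*Lifting.* By (F3), a fibration of E(M) is represented by a fibration (x → u) → (y → v) between fibrant objects of A(M), with u → v a fibration. The composite $x\to y\times_vu\to y$ is then a fibration too. By (F3) again, any square in E(M) from a special map to this map is represented by a strict square.

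If a → b or x → y is a weak equivalence, first choose a lift b → x. Then extend $m\sqcup_ab\to u$ to n over v. This solves the square. So special maps are cofibrations, and trivial special maps lift against all fibrations.

*Factorization.* Represent a map by (x → m) → (x′ → m′) with x cofibrant. Factor x → b → x′ as a cofibration followed by a fibration, choosing either one to be trivial. Factor $m\sqcup_xb\to n\to m'$ as a trivial cofibration followed by a fibration. Then

$$(x\to m)\to(b\to n)\to(x'\to m')$$

is a special map followed by a fibration, and the chosen factor is a weak equivalence.

By the retract argument, the cofibrations are the retracts of special maps and the trivial cofibrations are the retracts of trivial special maps. This completes the axioms.

Assertion 1 holds because dom has a fully faithful right adjoint. Assertion 2 is immediate for special and trivial special maps, and passes to retracts.

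For assertion 3, a cofibrant object is a retract of some (b → n), where b is cofibrant and b → n is a trivial cofibration. This arrow is equivalent to δn, with n cofibrant. The essential image of δ and the class of cofibrant objects of M are closed under retracts. ∎

The next lemma turns a resolution of E(M) into ordinary Quillen functors.

**Lemma 6.2.** *Let π: K → E(M) be a resolution with K ordinary, and put Φ = cod∘π. Let G be the ordinary category of triples (k, m, Φk → m). Then the projection q: G → M is a resolution, whose left class consists of the maps with K-component in 𝓛. For the lifted model structures, the functors*

$$\iota:M\to G,\quad m\mapsto(\varnothing,m),\qquad\quad\beta:K\to G,\quad k\mapsto(k,\Phi k)$$

*are left Quillen, and qι = id and qβ = Φ.*

*Proof.* Limits in G are computed componentwise. The colimit of a diagram $(k_d,m_d)$ is

$$\Big(\operatorname{colim}k_d,\ \ \Phi(\operatorname{colim}k_d)\sqcup_{\operatorname{colim}\Phi k_d}\operatorname{colim}m_d\Big).$$

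So G is bicomplete. Since Φ∅ = ∅, the functor q preserves initial and terminal objects.

By adjunction, regard the structure map of (k,m) as πk → δm. Let the right class of G consist of the maps (k,m) → (k′,m′) such that k → k′ is in 𝓡 and $\pi k\to\pi k'\times_{\delta m'}\delta m$ is an equivalence.

For (R1), take a map (k,m) → (k′,m′) and a factorization m → m″ → m′. Lift the factorization

$$\pi k\to\pi k'\times_{\delta m'}\delta m''\to\pi k'$$

to k → k″ → k′. Then (k″,m″) gives the required factorization in G.

For (R2), take a square from a left map $(k_1,m_1)\to(k_2,m_2)$ to a right map $(k_3,m_3)\to(k_4,m_4)$, and a filler $m_2\to m_3$. The composite $\pi k_2\to\delta m_2\to\delta m_3$ and the pullback condition give a filler $\pi k_2\to\pi k_3$. Lift it to K by (R2). The resulting pair of fillers is a map of G, because spaces of maps into $\delta m_3$ are sets.

Finally, ι and β are left adjoint to the two projections. They preserve cofibrations and trivial cofibrations, by the definition of the lifted structures and Lemma 6.1(2). ∎

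## 7. Proof of Theorem A

Let $W_n\subset\mathrm{Fun}([n],\mathbf{Mod})$ be the wide subcategory of objectwise Quillen equivalences. By (F4), it suffices to show that

$$|W_n|\to\mathrm{Map}([n],\mathbf{Bic})$$

is an equivalence for every n. By (F1), its homotopy fiber over $C_\bullet$ is the classifying space of the ∞-category 𝒫 of diagrams $M_\bullet:[n]\to\mathbf{Mod}$ equipped with an equivalence $\Gamma M_\bullet\simeq C_\bullet$.

We show that 𝒫 is nonempty and that every functor S → 𝒫 from a finite poset is nullhomotopic. This implies that |𝒫| is contractible, because every map from a sphere to |𝒫| is represented on an iterated barycentric subdivision of the boundary of a simplex.

By the universal property of localization, a functor S → 𝒫 amounts to a diagram $M_\bullet:S\times[n]\to\mathbf{Mod}$ together with a natural transformation

$$\varepsilon_M:M^c_{(s,i)}\to C_i$$

whose components are localizations at the weak equivalences. Fix such data, allowing S to be empty.

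**Step 1: a diagram that extends over the cone.** Let $S^\triangleright$ be S with a new greatest element ∞, and put $J=S^\triangleright\times[n]$. Define $E_\bullet:J\to\mathbf{Bic}$ by

$$E_{(s,i)}=E(M_{(s,i)}),\qquad E_{(\infty,i)}=C_i,$$

using the natural transformation $g:E(M_{(s,i)})\xrightarrow{\mathrm{dom}}\Gamma M_{(s,i)}\simeq C_i$. Extend g by the identity at ∞.

Give $C_i$ the trivial model structure, and give the other terms the structures of Lemma 6.1. All transition functors preserve cofibrations and trivial cofibrations. Each component of g is a localization at the weak equivalences.

Proposition 5.1 gives $K_\bullet:J\to\mathbf{Mod}$ and $\pi:K_\bullet^c\to E_\bullet$. By Lemma 3.3, the components of $\varepsilon_K=g\pi$ are localizations at the weak equivalences. So $(K_\bullet,\varepsilon_K)$ is a functor $S^\triangleright\to\mathcal P$. In particular 𝒫 is nonempty, and the restriction of this functor to S is nullhomotopic.

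It remains to connect that restriction to $(M_\bullet,\varepsilon_M)$. From now on, j ranges over S × [n].

**Step 2: an intermediate diagram.** Apply Lemma 6.2 to each $\pi_j$, obtaining $\Phi_j$, $G_j$, $q_j$, $\iota_j$ and $\beta_j$. For j ≤ j′, write $F:M_j\to M_{j'}$ for the transition functor and U for its right adjoint. Applying cod to the transformations of Proposition 5.1 gives maps $F\Phi_j\to\Phi_{j'}$ compatible with composition. Define

$$G_j\to G_{j'},\qquad(k,m)\mapsto\big(k,\ Fm\sqcup_{F\Phi_jk}\Phi_{j'}k\big).\tag{6}$$

This functor is left adjoint to (k,m′) ↦ (k,Um′). The right adjoints compose coherently, so the functors (6) do too.

Let (k,m) → (k′,m′) be a map with k → k′ in $\mathcal L_j$. Since cod preserves pushouts, Proposition 5.1(1) gives

$$\Phi_{j'}k'\cong\Phi_{j'}k\sqcup_{F\Phi_jk}F\Phi_jk'.$$

Hence the second component of its image under (6) is a pushout of Fm → Fm′. As $\mathcal L_j\subset\mathcal L_{j'}$, the functor (6) is left Quillen. We obtain a diagram $G_\bullet:S\times[n]\to\mathbf{Mod}$. Formula (6) also shows that

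$$M_\bullet\xrightarrow{\ \iota\ }G_\bullet\xleftarrow{\ \beta\ }K_\bullet\tag{7}$$

are natural transformations of diagrams in **Mod**.

**Step 3: compatibility with $C_\bullet$.** If (k,m) is cofibrant in $G_j$, then ∅ → k lies in $\mathcal L_j$, so $F\Phi_jk\to\Phi_{j'}k$ is invertible. The canonical map from Fm to the second component of (6) is then invertible. Thus $q:G_\bullet^c\to M_\bullet^c$ is a natural transformation.

Put $\varepsilon_G=\varepsilon_Mq$. By Lemma 3.3 its components are localizations at the weak equivalences, so $(G_\bullet,\varepsilon_G)$ is a functor S → 𝒫. Since qι = id, we have $\varepsilon_G\iota\simeq\varepsilon_M$.

By Lemma 6.1(3), the natural transformation $\pi:K_\bullet^c\to E(M_\bullet)$ factors through the objectwise fully faithful transformation $\delta:M_\bullet^c\to E(M_\bullet)$. Applying cod identifies the factor with Φ. So π ≃ δΦ naturally in j, and (5) gives

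$$\varepsilon_K=g\pi\simeq g\delta\Phi\simeq\varepsilon_M\Phi=\varepsilon_Mq\beta=\varepsilon_G\beta.$$

Therefore (7) is a zigzag in Fun(S,𝒫). The given functor S → 𝒫 is thus homotopic to a nullhomotopic one. This proves Theorem A. ∎

**Proof of Theorem B(3) and B(4).** Take n = 0 above. Every map in 𝒫 is a Quillen equivalence, by (F1).

If S is a point, we obtain left Quillen equivalences

$$M\to G\leftarrow K_s\to K_\infty.$$

Here $K_\infty$ carries the lift of a trivial model structure, so it is proper by Lemma 3.3. This proves (4).

For (3), let S consist of two incomparable points, sent to M and N using the given equivalence ΓM ≃ ΓN. We obtain a zigzag in 𝒫,

$$M\to G\leftarrow K_s\to K_\infty\leftarrow K_{s'}\to G'\leftarrow N,$$

which therefore induces that equivalence. ∎
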